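\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{repExtension}{Theorem \ref{extension}}
\newtheorem*{repLinks}{Theorem \ref{links}}
\newtheorem*{repClosures}{Corollary \ref{closures}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\U{\mathrm{U}}
\def\SU{\mathrm{SU}}
\def\SO{\mathrm{SO}}
\def\Hom{\mathrm{Hom}}
\def\sign{\mathrm{sign}}
\def\re{\mathrm{Re}\,}
\def\one{\mathbf{1}}
\def\ii{\mathbf{i}}
\def\jj{\mathbf{j}}
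\def\wt{\widetilde}

\title{Representations of parafree groups and links in homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every unitary representation of a free group extends to each finitely generated overgroup with the same nilpotent quotients. We deduce that there is a link in a homology $3$-sphere which is not topologically concordant to any link in $S^3$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A classical theorem of Murray Gerstenhaber and Oscar Rothaus \cite{GR} says that $k$ equations in $k$ unknowns can be solved in any compact connected Lie group, provided that their matrix of total exponents is nonsingular. The proof computes the degree of a word map. James Howie \cite{Howie} used an equivariant degree to settle the Scott--Wiegold conjecture. Iv\'an Sadofschi Costa \cite{SC20} used a degree in $\SO(3)$ to show that $A_5$ fixes a point in every finite contractible $2$-complex on which it acts. In his proof, a representation that is visible in the Poincar\'e homology sphere is shown to persist in every acyclic $2$-complex of the same kind. With Kevin Piterman he later treated all finite groups \cite{SC21,PSC}, proving the compact case of a conjecture of Carles Casacuberta and Warren Dicks \cite{CD}. A recent preprint \cite{OpenAI} announces that nonsingular systems over arbitrary groups have solutions in an overgroup.

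All of these results depend on counting equations. They apply to $2$-complexes, where homology controls the number of relators. For a general group there is no such control, as the recent examples of a relation gap confirm \cite{BBMN}. We show that the count can be dropped when the coefficients form a free group. Call a finitely generated group \textit{weakly parafree of rank $r$} if it has the same lower central quotients as the free group $F_r$. The fundamental group of any finite complex with the homology of a wedge of $r$ circles is an example, whatever the dimension of the complex.

\begin{repExtension}
Let $\pi$ be weakly parafree of rank $r$ and let $\mu\colon F_r\to\pi$ be onto on $H_1$. Let $U$ be one of the groups $\U(n)$, $\SU(n)$, $\SO(n)$. Then every homomorphism $F_r\to U$ extends to $\pi$. The extension can be chosen in the irreducible component of $\Hom(\pi,U)$ that contains the trivial representation.
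\end{repExtension}

This allows us to carry the representation of the Poincar\'e sphere across $4$-manifolds. Two links in homology $3$-spheres are \textit{concordant} if they cobound disjoint annuli in a homology cobordism. Adam Levine \cite{ALevine} found knots in homology spheres that are not smoothly concordant to any knot in $S^3$; see also \cite{HLL}. His proof uses Heegaard Floer homology and says nothing about the topological category, where every homology sphere bounds a contractible manifold. There the following question, for knots and for links, has to our knowledge remained open.

\begin{question}\label{question}
Is every link in a homology $3$-sphere topologically concordant to a link in $S^3$?
\end{question}

Christopher Davis \cite{Davis20,Davis23} gave evidence for a positive answer. He showed that it holds modulo every term of the solvable filtration and of the Whitney tower filtration. Our main application is that the answer is negative.

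\begin{repLinks}
For every $r\geq 2$ there is an $r$-component link in a homology $3$-sphere which is not topologically concordant, in any homology cobordism, to a link in $S^3$.
\end{repLinks}

The second application concerns equations over groups. Inside the pronilpotent completion of a free group there are two natural algebraic closures. One was introduced by Jerome Levine \cite{Lev89} and uses contractible systems of equations. The other uses acyclic systems \cite{FOS,Cha}. As far as we know, it had not been decided whether they coincide.

\begin{repClosures}
The contractible closure of $F_2$ is a proper subgroup of its acyclic closure.
\end{repClosures}

The study of links through signatures on varieties of unitary representations is due to J. Levine \cite{Lev94}. The closest earlier result we know of is an extension theorem of Pierre Vogel, which is used in \cite{Lev07} to show that unitary signatures of boundary links are concordance invariants. To our knowledge it covers the setting of the contractible closure, where $F_r$ normally generates $\pi$. In that setting only the trivial representation of $\pi$ kills $F_r$. Theorem \ref{extension} allows other representations to do so. We show that they do not contribute to the degree by using the conjugation action, an idea in the spirit of \cite{Howie}.

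Two problems are left unsolved. We do not answer Question \ref{question} for knots. We also do not settle the Casacuberta--Dicks conjecture for infinite complexes; Remark \ref{limits} explains where the method stops.

Section \ref{secParafree} collects the group theory that we need. In Section \ref{secModuli} we describe the representations of a weakly parafree group near the trivial one, and in Section \ref{secDegree} we compute a degree and obtain Theorem \ref{extension}. Section \ref{secEquations} contains the consequences for equations. In Section \ref{secSignatures} we recall the facts about signatures that are used in Section \ref{secLinks} to prove Theorem \ref{links}.

\section{Weakly parafree groups}\label{secParafree}

The lower central series of $\pi$ is given by $\gamma_1\pi=\pi$ and $\gamma_{k+1}\pi=[\pi,\gamma_k\pi]$. Homology has integer coefficients unless stated otherwise.

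\begin{definition}
A finitely generated group $\pi$ is \textit{weakly parafree of rank $r$} if $\pi/\gamma_k\pi\cong F_r/\gamma_kF_r$ for all $k$. A homomorphism $\pi\to\Pi$ is a \textit{nilpotent equivalence} if it induces an isomorphism $\pi/\gamma_k\pi\to\Pi/\gamma_k\Pi$ for all $k$.
\end{definition}

\begin{theorem}[Stallings \cite{Stallings}]\label{stallings}
A homomorphism which is bijective on $H_1$ and onto on $H_2$ is a nilpotent equivalence.
\end{theorem}

\begin{lemma}\label{criteria}
Let $h\colon\pi\to\Pi$ be a homomorphism of finitely generated groups which is onto on $H_1$. Then $h$ is a nilpotent equivalence in each of the following cases.
\begin{enumerate}
\item[(i)] The groups $\pi$ and $\Pi$ are weakly parafree of the same rank.
\item[(ii)] For every $k$, the projection $\pi\to\pi/\gamma_k\pi$ factors through $h$.
\end{enumerate}
\begin{proof}
A subset of a nilpotent group which generates the abelianization generates the group. So each map $\pi/\gamma_k\pi\to\Pi/\gamma_k\Pi$ is onto. In case (i) it is injective because finitely generated nilpotent groups are Hopfian. In case (ii) it has a left inverse.
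\end{proof}
\end{lemma}

Both applications start from the standard presentation of the fundamental group of the Poincar\'e sphere. We identify $\SU(2)$ with the unit quaternions.

\begin{lemma}\label{poincare}
Let $F=F(a,s)$ and consider the words
\[u_1=a^2s^{-3},\qquad u_2=a^2(s^{-1}a)^{-5}.\]
Their classes form a basis of $H_1(F)$. There is a homomorphism $\beta_*\colon F\to\SU(2)$ with $\beta_*(u_1)=\beta_*(u_2)=1$ and $\beta_*(a)=\ii$.
\begin{proof}
The classes are $(2,-3)$ and $(-3,5)$, which have determinant $1$. Since $\cos^2(\pi/5)<3/4$, there is a real number $c$ such that $\frac12+\cos(\pi/5)\,\ii+c\,\jj$ has norm $1$. Send $s$ to this quaternion and $a$ to $\ii$. The images of $a$, $s$ and $s^{-1}a$ have real parts $\cos(\pi/2)$, $\cos(\pi/3)$ and $\cos(\pi/5)$. Hence $a^2$, $s^3$ and $(s^{-1}a)^5$ are all sent to $-1$.
\end{proof}
\end{lemma}

\section{A moduli of representations}\label{secModuli}

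From now on $U$ is one of the groups $\U(n)$, $\SU(n)$, $\SO(n)$, and $\|\cdot\|$ is the operator norm. For a finitely generated group $\pi$ we write $R(\pi)=\Hom(\pi,U)$. A choice of generators exhibits $R(\pi)$ as a compact real algebraic set, and a homomorphism $h\colon\pi\to\Pi$ induces a polynomial map $h^*\colon R(\Pi)\to R(\pi)$. We have $R(F_r)=U^r$. The trivial representation of any group is denoted by $\one$.

\begin{lemma}\label{local}
Let $\mu\colon F_r\to\pi$ be a nilpotent equivalence, with $\pi$ finitely generated. Then $\mu^*$ maps a neighbourhood of $\one$ in $R(\pi)$ homeomorphically onto a neighbourhood of $\one$ in $U^r$, and the inverse map is real analytic.
\begin{proof}
Let $x_1,\ldots,x_r$ be a basis of $F_r$. Since $\mu$ is onto on $H_1$, the group $\pi$ is generated by the $\mu(x_i)$ and by finitely many elements of $[\pi,\pi]$. This gives an epimorphism onto $\pi$ from a free group $\Phi=F(x_1,\ldots,x_r,y_1,\ldots,y_k)$, together with words $c_j\in[\Phi,\Phi]$ such that $y_j=c_j$ holds in $\pi$. Let
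\[\pi_0=\langle x_1,\ldots,x_r,y_1,\ldots,y_k\mid y_1=c_1,\ldots,y_k=c_k\rangle,\]
so that $R(\pi)\subseteq R(\pi_0)\subseteq U^r\times U^k$. The word map of each $c_j$ has zero differential at $\one$. By the implicit function theorem, $R(\pi_0)$ agrees near $\one$ with the graph of an analytic map $X\mapsto Y(X)$, defined on a ball around $\one\in U^r$.

It remains to prove that this graph lies in $R(\pi)$. Let $w\in\Phi$ be trivial in $\pi$. For each $m$ consider the maps
\[F_r/\gamma_mF_r\longrightarrow\pi_0/\gamma_m\pi_0\longrightarrow\pi/\gamma_m\pi.\]
The first is onto, because $F_r\to\pi_0$ is onto on $H_1$, and the composite is bijective. Thus the second map is injective and $w$ represents an element of $\gamma_m\pi_0$.

Let $t$ be the distance from $X$ to $\one$. The representation $(X,Y(X))$ sends each fixed element of $\pi_0$ to $1+O(t)$. From the inequality $\|[A,B]-1\|\leq2\|A-1\|\,\|B-1\|$ we see that it sends each fixed element of $\gamma_m\pi_0$ to $1+O(t^m)$. Therefore the analytic function $w(X,Y(X))-1$ vanishes to infinite order at $\one$. So it vanishes on the whole ball.
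\end{proof}
\end{lemma}

Let $\pi$ be weakly parafree of rank $r$. By Lemma \ref{criteria}(i) there is a nilpotent equivalence $F_r\to\pi$. By Lemma \ref{local}, the point $\one\in R(\pi)$ has a semialgebraic neighbourhood $O$ which is a connected analytic manifold of dimension $r\dim U$.

\begin{definition}
The \textit{canonical component} $C(\pi)$ is the Zariski closure of $O$ in $R(\pi)$.
\end{definition}

A polynomial which vanishes on a nonempty open subset of $O$ vanishes on $O$. Hence $C(\pi)$ is the Zariski closure of every sufficiently small neighbourhood of $\one$, and it does not depend on any choice.

\begin{proposition}\label{component}
Let $\pi$ be weakly parafree of rank $r$.
\begin{enumerate}
\item[(i)] The set $C(\pi)$ is irreducible of dimension $r\dim U$. It is invariant under conjugation by any unitary matrix that normalizes $U$.
\item[(ii)] Let $h\colon\pi\to\Pi$ be a nilpotent equivalence, with $\Pi$ finitely generated. Then $h^*$ restricts to a homeomorphism between neighbourhoods of the trivial representations, and $h^*C(\Pi)\subseteq C(\pi)$.
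\end{enumerate}
\begin{proof}
If a product of two polynomials vanishes on the connected analytic manifold $O$, then one of the factors does. So $C(\pi)$ is irreducible. A semialgebraic set and its Zariski closure have the same dimension \cite[Proposition 2.8.2]{BCR}. Conjugation is an algebraic automorphism of $R(\pi)$ that fixes $\one$, so it preserves $C(\pi)$.

For (ii), choose a nilpotent equivalence $\mu\colon F_r\to\pi$ and apply Lemma \ref{local} to $\mu$ and to $h\mu$. This gives the first claim. The second follows by taking Zariski closures.
\end{proof}
\end{proposition}

\section{A degree argument}\label{secDegree}

In this section homology and cohomology have coefficients in $\FF_2$. We use the fundamental class of a real algebraic set.

\begin{theorem}[{Borel--Haefliger, see \cite[Sections 11.1 and 11.3]{BCR}}]\label{BH}
Let $C$ be a compact real algebraic set of dimension $d$. In any semialgebraic triangulation of $C$, the sum of the $d$-simplices is a cycle modulo $2$. Its class $[C]\in H_d(C)$ does not depend on the triangulation.
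\end{theorem}

Let $D\cong(\Z/2)^n$ be the group of diagonal matrices with entries $\pm1$. We write $H_D^*$ for Borel equivariant cohomology. The ring $\Lambda=H^*(BD)$ is a polynomial ring, and its elements of degree $1$ are the characters $D\to\Z/2$. The next lemma is a form of the localization theorem.

\begin{lemma}\label{localization}
Let $D$ act by algebraic automorphisms on a compact real algebraic set $C$ of dimension $d$. Let $Z\subseteq C$ be a closed invariant subset without fixed points. If $\xi\in H^d(C)$ is the image of a class $\wt\xi\in H^d_D(C,C-Z)$, then $\langle\xi,[C]\rangle=0$.
\begin{proof}
Consider the Serre spectral sequence of the Borel fibration of $C$. Its top row is row $d$, so there is a $\Lambda$-linear edge homomorphism $H_D^*(C)\to H^{*-d}(BD;H^d(C))$. The class $[C]$ is $D$-invariant by Theorem \ref{BH}. Evaluating on it, we obtain a $\Lambda$-linear map
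\[I\colon H_D^*(C,C-Z)\longrightarrow H_D^*(C)\longrightarrow\Lambda\]
of degree $-d$, and $I(\wt\xi)=\langle\xi,[C]\rangle\in\Lambda^0$.

The stabilizer $D_z$ of a point $z\in Z$ is a proper subgroup, so it is killed by a nonzero character $\chi$. The orbit of $z$ has an invariant open neighbourhood which maps equivariantly to $D/D_z$, and $\chi$ vanishes in the equivariant cohomology of this neighbourhood. Cover $Z$ by finitely many such neighbourhoods, with characters $\chi_1,\ldots,\chi_m$, and let $N$ be their union. Then $e=\chi_1\cdots\chi_m$ vanishes in $H_D^*(N)$.

By excision, $H_D^*(C,C-Z)\cong H_D^*(N,N-Z)$ is a module over $H_D^*(N)$. Hence $e\,\wt\xi=0$ and $e\,I(\wt\xi)=0$. Since $e\neq0$ and $\Lambda$ is a domain, $I(\wt\xi)=0$.
\end{proof}
\end{lemma}

\begin{theorem}\label{extension}
Let $\pi$ be weakly parafree of rank $r$ and let $\mu\colon F_r\to\pi$ be onto on integral $H_1$. Then $\mu^*\colon C(\pi)\to U^r$ has odd degree, that is, $(\mu^*)_*[C(\pi)]=[U^r]$. In particular it is onto, and every homomorphism $F_r\to U$ extends to $\pi$.
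\begin{proof}
By Lemma \ref{criteria}(i), $\mu$ is a nilpotent equivalence. Put $C=C(\pi)$ and $d=r\dim U$, and let $f\colon C\to U^r$ be the restriction of $\mu^*$. The group $D$ acts on $C$ and $U^r$ by conjugation, and $f$ is equivariant. By Lemma \ref{local}, $\one$ is an isolated point of $f^{-1}(\one)$. So
\[f^{-1}(\one)=\{\one\}\sqcup Z\]
with $Z$ closed and invariant.

We claim that $Z$ has no fixed points. A representation fixed by $D$ takes values in the diagonal matrices, so it factors through the abelianization of $\pi$. If it also kills $\mu(F_r)$, which generates the abelianization, then it is trivial. This proves the claim.

The cohomology of the pair $(U^r,U^r-\{\one\})$ is $\FF_2$, concentrated in degree $d$. Therefore its generator lifts to a class $\delta\in H_D^d(U^r,U^r-\{\one\})$. By excision we can write
\[f^*\delta=\delta_0+\delta_Z\in H_D^d(C,C-\{\one\})\oplus H_D^d(C,C-Z).\]
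The degree of $f$ modulo $2$ is the sum of the values on $[C]$ of the images of $\delta_0$ and $\delta_Z$ in $H^d(C)$. The first value is $1$, because $f$ is a homeomorphism near $\one$. The second is $0$ by Lemma \ref{localization}.

Thus the degree is odd. Finally, $U^r$ is a closed connected manifold, so its fundamental class does not come from a proper subset. Hence $f$ is onto.
\end{proof}
\end{theorem}

\begin{remark}\label{limits}
The free group cannot be replaced by an arbitrary group, since any homomorphism from a perfect group to the trivial group is a nilpotent equivalence. In the equivariant problem of \cite{SC20}, the role of $\one$ is played by an irreducible representation of $A_5$ in $\SO(3)$. Its centralizer is trivial, so nothing takes the place of $D$. For this reason the proof above does not carry over to that problem.
\end{remark}

\section{Equations over groups}\label{secEquations}

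We first note that the extension can be made in finite groups.

\begin{corollary}
Let $\mu\colon F_r\to\pi$ be as in Theorem \ref{extension}. For every homomorphism $\phi$ from $F_r$ to a finite group $Q$, there are a finite group $Q'\supseteq Q$ and a homomorphism $\pi\to Q'$ extending $\phi$.
\begin{proof}
Embed $Q$ in some $\U(n)$ and extend $\phi$ to $\rho\colon\pi\to\U(n)$. The group generated by $Q$ and $\rho(\pi)$ is finitely generated and linear, hence residually finite by Malcev's theorem. So it has a finite quotient $Q'$ into which $Q$ injects.
\end{proof}
\end{corollary}

Let $F$ be a free group of finite rank and let $\wt F=\varprojlim F/\gamma_kF$. We regard $F$ as a subgroup of $\wt F$. Consider a finite system of equations
\[y_i=w_i,\qquad w_i\in F*F(y_1,\ldots,y_k),\qquad i=1,\ldots,k.\]
The system is \textit{acyclic} if every unknown has total exponent $0$ in every $w_i$. It is \textit{contractible} if every $w_i$ lies in the normal closure of $F$. Contractible systems are acyclic, and an acyclic system has a unique solution in $\wt F$. The elements that occur in solutions of contractible systems form a subgroup $F^c\subseteq\wt F$, the \textit{contractible closure}. Those that occur in solutions of acyclic systems form the \textit{acyclic closure} $F^a\supseteq F^c$ (see \cite{Lev89,FOS,Cha}).

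\begin{corollary}\label{closures}
If $F$ is free of rank $2$, then $F^c\neq F^a$.
\begin{proof}
Identify $F$ with the subgroup of $E=F(a,s)$ generated by the words $u_1,u_2$ of Lemma \ref{poincare}. The inclusion is a nilpotent equivalence by Lemma \ref{criteria}(i). Thus $F\subseteq E\subseteq\wt E=\wt F$. Since $E=[E,E]F$, we can write
\[a=c_1(a,s)\,v_1,\qquad s=c_2(a,s)\,v_2,\]
where $c_1,c_2$ are products of commutators and $v_1,v_2\in F$. This says that $(a,s)$ solves an acyclic system. So $a,s\in F^a$.

Suppose that $a,s\in F^c$. By putting two systems side by side, we find one contractible system whose solution includes $a$ and $s$. Let $\pi\subseteq\wt F$ be generated by $F$ and this solution. Then $\pi$ is finitely generated and contains $E$. The equations show that $\pi$ is the normal closure of $F$ in $\pi$. In particular $F\to\pi$ is onto on $H_1$. Each projection $F\to F/\gamma_kF$ extends to $\wt F$, so $\pi$ is weakly parafree of rank $2$ by Lemma \ref{criteria}(ii).

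The inclusion $E\to\pi$ is also onto on $H_1$. By Theorem \ref{extension}, $\beta_*$ extends to a homomorphism $\pi\to\SU(2)$. This homomorphism kills $F$, hence all of $\pi$. But $\beta_*(a)=\ii$, a contradiction.
\end{proof}
\end{corollary}

\section{Signatures}\label{secSignatures}

Manifolds are compact, connected and oriented. A \textit{homology cobordism} from $M$ to $M'$ is a topological $4$-manifold $W$ with $\partial W=M\sqcup-M'$ and $H_*(W,M)=H_*(W,M')=0$.

\begin{definition}
Let $L\subset Y$ and $L'\subset Y'$ be ordered oriented links in homology $3$-spheres. They are \textit{topologically concordant} if there is a homology cobordism from $Y$ to $Y'$ containing disjoint locally flat annuli $A_i$ with $\partial A_i=L_i\sqcup-L_i'$.
\end{definition}

We write $M_L$ for the result of zero-framed surgery on $L$. The following lemma is standard.

\begin{lemma}\label{cobordism}
Suppose that $L$ and $L'$ are topologically concordant and that the linking numbers of $L$ vanish. Then there is a homology cobordism $W$ from $M_L$ to $M_{L'}$ in which corresponding meridians of $L$ and $L'$ are freely homotopic.
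\begin{proof}
Each annulus has a tubular neighbourhood $A_i\times D^2$ \cite[Section 9.3]{FQ}. We choose its framing to extend the zero framing of $L_i$. Let $E$ be the exterior of the annuli, and let $X$ and $X'$ be the exteriors of $L$ and $L'$. By the Mayer--Vietoris sequence, $H_*(E,X)=H_*(E,X')=0$.

The longitude of $L_i$ is null-homologous in $X$. So the parallel of $L_i'$ given by the framing is null-homologous in $E$, and hence in $X'$. It is therefore the zero-framed longitude. Now glue a copy of $D^2\times S^1\times[0,1]$ to $E$ for each annulus, filling in these longitudes. The result is $W$.
\end{proof}
\end{lemma}

Atiyah, Patodi and Singer associate a real number $\eta(M,\alpha)$ to a closed $3$-manifold $M$ and a representation $\alpha\colon\pi_1(M)\to\U(n)$. It is often called the $\rho$-invariant. It depends only on the conjugacy class of $\alpha$, is additive under direct sums, and changes sign with the orientation. Its main property is the following.

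\begin{theorem}[{\cite[Theorem 2.4]{APS}}]\label{APS}
Let $W$ be a $4$-manifold and let $\alpha\colon\pi_1(W)\to\U(n)$ be a representation. Let $\sign_\alpha(W)$ be the signature of the intersection form on $H_2(W;\alpha)$. Then the sum of the invariants $\eta(N,\alpha)$ over the components $N$ of $\partial W$ equals $n\,\sign(W)-\sign_\alpha(W)$.
\end{theorem}

The theorem is proved in \cite{APS} for smooth $W$, and the topological case follows. Indeed, $W$ becomes smoothable after connected sum with a suitable closed simply connected manifold \cite[Sections 8.6 and 10.1]{FQ}. Such a sum does not change $n\,\sign(W)-\sign_\alpha(W)$.

\begin{lemma}\label{generic}
Let $W$ be a homology cobordism from $M$ to $M'$. There is a Zariski closed subset $B\subseteq R(\pi_1(W))$, with $\one\notin B$, such that $\eta(M,\rho)=\eta(M',\rho)$ for every $\rho\notin B$.
\begin{proof}
The pair $(W,M)$ has the homotopy type of a finite CW pair \cite{West}. So $H_*(W,M;\rho)$ is computed by a finite complex of vector spaces, of fixed dimensions, whose differentials depend polynomially on $\rho$. This complex is acyclic for $\rho=\one$. Let $B$ be the set where some differential has smaller rank than it has at $\one$. Then $B$ is Zariski closed and the complex is acyclic outside $B$.

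If $\rho\notin B$, then $H_2(M;\rho)\to H_2(W;\rho)$ is onto. Hence the twisted intersection form of $W$ is zero. The ordinary intersection form is zero for the same reason, and Theorem \ref{APS} applies.
\end{proof}
\end{lemma}

We need one computation. Let $J$ be a knot in $S^3$ and let $\omega$ be a complex number of modulus $1$ which is not a root of its Alexander polynomial. For the character sending the meridian to $\omega$, the invariant $\eta(M_J,\omega)$ is the Levine--Tristram signature of $J$ at $\omega$, up to a sign convention \cite{Litherland,Lev94}. From now on $J$ is a trefoil knot, and this gives
\begin{equation}\label{trefoil}
|\eta(M_J,\omega)|=\begin{cases}0&\text{if }\re\omega>1/2,\\ 2&\text{if }\re\omega<1/2,\end{cases}
\qquad\quad \eta(M_J,\overline\omega)=\eta(M_J,\omega).
\end{equation}

\section{Links in homology spheres}\label{secLinks}

In this section $U=\SU(2)$. Consider the $3$-manifold
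\[M=M_J\,\#\,(S^1\times S^2),\qquad \pi=\pi_1(M)=\pi_1(M_J)*\langle s\rangle.\]
Let $a\in\pi_1(M_J)$ be a meridian of $J$ and let $F=F(a,s)$. There is an inclusion $\iota\colon F\to\pi$. Abelianizing the first free factor gives a retraction $q\colon\pi\to F$. By Lemma \ref{criteria}(ii), $\iota$ is a nilpotent equivalence, so $\pi$ is weakly parafree of rank $2$.

\begin{lemma}\label{etaM}
Every $\alpha\in C(\pi)$ has the form $\beta q$, where $\beta=\alpha\iota\colon F\to\SU(2)$. Moreover, for any $\beta\colon F\to\SU(2)$ we have
\[|\eta(M,\beta q)|=\begin{cases}0&\text{if }\re\beta(a)>1/2,\\ 4&\text{if }\re\beta(a)<1/2.\end{cases}\]
\begin{proof}
If $\alpha$ is close to $\one$, then so is $\alpha\iota q$, and these two representations agree on $F$. By Lemma \ref{local} they are equal. The condition $\alpha=\alpha\iota q$ is Zariski closed, so it holds on $C(\pi)$.

Let $V$ be the boundary connected sum of $M_J\times[0,1]$ and $S^1\times D^3$. Its boundary is $M\sqcup-M_J$ and its fundamental group is $\pi$. With any coefficients, the second homology of $V$ comes from $M_J$, so both signatures of $V$ vanish. By Theorem \ref{APS}, $\eta(M,\beta q)=\eta(M_J,\beta q)$. On $\pi_1(M_J)$ the representation $\beta q$ is the sum of the characters given by the two eigenvalues $\omega,\overline\omega$ of $\beta(a)$. Since $\re\omega=\re\beta(a)$, the result follows from \eqref{trefoil}.
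\end{proof}
\end{lemma}

Now we construct the link. Let $g_1,g_2\subset M$ be disjoint embedded curves representing the words $u_1,u_2$ of Lemma \ref{poincare}. Let $X$ be their exterior and let $m_i\subset\partial X$ be any parallel copy of $g_i$. Fill $\partial X$ with two solid tori whose meridians are $m_1$ and $m_2$. Call the resulting manifold $Y$, and let $L\subset Y$ be the link formed by the two cores.

\begin{lemma}\label{theLink}
The manifold $Y$ is a homology sphere, $L$ has linking number $0$, and $M_L=M$. The meridian $m_i$ of $L$ represents the conjugacy class of $\iota(u_i)$ in $\pi$.
\begin{proof}
The classes of $g_1,g_2$ form a basis of $H_1(M)\cong\Z^2$. By Poincar\'e duality there are closed surfaces $\Sigma_1,\Sigma_2\subset M$ with $\Sigma_i\cdot g_j=\delta_{ij}$. The surface $\Sigma_i\cap X$ shows that the meridian $\ell_i$ of $g_i$ is null-homologous in $X$. Therefore $H_1(X)\to H_1(M)$ is an isomorphism, and $m_1,m_2$ is a basis of $H_1(X)$. It follows that $H_1(Y)=0$.

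The curve $\ell_i$ meets $m_i$ once, so it is a longitude of $L_i$. Since it is null-homologous in $X$, the linking number is $0$ and $\ell_i$ gives the zero framing. Filling $X$ along $\ell_1$ and $\ell_2$ recovers $M$. Finally, $m_i$ is homotopic to $g_i$ in $M$.
\end{proof}
\end{lemma}

The representation $\beta_*q$ kills both meridians of $L$ and has nonzero $\eta$-invariant. For a link in $S^3$, a representation that kills the meridians is trivial. Theorem \ref{extension} lets us compare these two situations.

\begin{theorem}\label{links}
The link $L\subset Y$ is not topologically concordant to any link in $S^3$. Consequently, for every $r\geq2$ there is an $r$-component link in $Y$ with the same property.
\begin{proof}
The second claim follows from the first by adding unknotted components, since a concordance restricts to sublinks.

Suppose that $L$ is concordant to $L'\subset S^3$. Let $M'=M_{L'}$ and let $W$ be a homology cobordism from $M$ to $M'$ as in Lemma \ref{cobordism}. Put $\pi'=\pi_1(M')$ and $\Pi=\pi_1(W)$, and join the base points by a path in $W$. The maps $\pi\to\Pi\leftarrow\pi'$ are bijective on $H_1$. They are onto on $H_2$, because $H_2(M)\cong H_2(W)\cong H_2(M')$ maps onto $H_2(\Pi)$. By Theorem \ref{stallings} both are nilpotent equivalences, so $\Pi$ and $\pi'$ are weakly parafree of rank $2$. Let $B\subseteq R(\Pi)$ be given by Lemma \ref{generic}.

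\smallskip
\textit{Step 1. The function $\eta(M',\cdot)$ vanishes on a neighbourhood $O'$ of $\one$ in $R(\pi')$.}
By Proposition \ref{component}(ii), a representation $\alpha'$ of $\pi'$ close to $\one$ extends to a representation $\rho$ of $\Pi$ close to $\one$. Then $\rho$ lies in $C(\Pi)-B$. Its restriction to $\pi$ lies in $C(\pi)$ and sends $a$ close to $1$. By Lemmas \ref{generic} and \ref{etaM},
\[\eta(M',\alpha')=\eta(M,\rho)=0.\]

\smallskip
\textit{Step 2. Let $m_1',m_2'\in\pi'$ be meridians of $L'$. There is $\varepsilon>0$ such that every $\alpha'\in R(\pi')$ with $\|\alpha'(m_i')-1\|<\varepsilon$ for $i=1,2$ lies in $O'$.}
Since $L'$ is a link in $S^3$, its meridians normally generate $\pi'$. So the continuous function $\alpha'\mapsto\max_i\|\alpha'(m_i')-1\|$ vanishes only at $\one$. We may take $O'$ open, and then this function has a positive lower bound on the compact set $R(\pi')-O'$.

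\smallskip
\textit{Step 3. Choice of a representation.}
Let $\mu\colon F\to\Pi$ be the composite of $\iota$ with $\pi\to\Pi$. The set $C(\Pi)$ is irreducible of dimension $6$ and is not contained in $B$. Thus $B\cap C(\Pi)$ has dimension at most $5$, and so does its image under the polynomial map $\mu^*$ \cite[Theorem 2.8.8]{BCR}. Hence this image has empty interior in $R(F)=\SU(2)^2$. Choose $\beta\in R(F)$ outside of it, and so close to $\beta_*$ that
\[\re\beta(a)<1/2,\qquad \|\beta(u_1)-1\|<\varepsilon,\qquad \|\beta(u_2)-1\|<\varepsilon.\]
By Theorem \ref{extension} there is $\rho\in C(\Pi)$ with $\rho\mu=\beta$. Our choice of $\beta$ ensures that $\rho\notin B$.

\smallskip
\textit{Step 4. The contradiction.}
By Proposition \ref{component}(ii) and Lemma \ref{etaM}, the restriction of $\rho$ to $\pi$ is $\beta q$, and $|\eta(M,\rho)|=4$. On the other hand, $m_i'$ is conjugate in $\Pi$ to $\mu(u_i)$, by Lemmas \ref{cobordism} and \ref{theLink}. Therefore
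\[\|\rho(m_i')-1\|=\|\beta(u_i)-1\|<\varepsilon\qquad(i=1,2).\]
By Steps 1 and 2, $\eta(M',\rho)=0$. As $\rho\notin B$, this contradicts Lemma \ref{generic}.
\end{proof}
\end{theorem}

\begin{remark}
The proof uses two meridians in an essential way. For a knot the groups above are weakly parafree of rank $1$. The canonical component then consists of abelian representations, and only the trivial one kills the meridian.
\end{remark}

\end{document}
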